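# Higher Casson-type invariants in the Torelli group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Morita, Sakasai and Suzuki conjectured that the core $d_1$ of the Casson invariant is the only rational difference between the lower central series and the Johnson filtration of the Torelli group. This is now a theorem when the genus is large compared with the degree. We show that outside this range there are arbitrarily many further invariants of the same kind. For each even $n\ge4$ and all large $g$ with $g+n/2$ odd, the kernel of the Johnson homomorphism on the Torelli Lie algebra has an $\mathrm{Sp}$-invariant minimal generator in degree $2(n^2-1)g-4$. It is detected by the queer Lie superalgebra $\mathfrak{psq}(n)$. It gives a mapping class group invariant homomorphism which, like $d_1$, is non-trivial arbitrarily deep in the Johnson filtration. In particular, the Johnson image has no presentation with relations of degree $O(g)$.

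## 1. Introduction and statements of the main results

Let $\mathcal M_g$ be the mapping class group of a closed surface of genus $g$, let $\mathcal I_g$ be its Torelli group, and let $H$ be the rational first homology of the surface. Write $\mathcal I_g(k)$ for the lower central series and $\mathcal M_g(k)$ for the Johnson filtration. Their rational graded Lie algebras are denoted by $\mathrm{Gr}\,\mathfrak t_g$ and $\mathfrak m_g$. The latter is the image of the Johnson homomorphisms. By Hain [H1] there is an exact sequence
$$0\to\mathfrak i_g\to\mathrm{Gr}\,\mathfrak t_g\to\mathfrak m_g\to0,$$
and $\mathfrak i_g(2)\cong\mathbb Q$. This summand is detected by Morita's homomorphism $d_1$, the core of the Casson invariant [M1].

Whether $\mathfrak i_g$ contains anything else was asked by Morita [M2, Problem 6.2], Habiro and Massuyeau [HM, §8], and Hain [H2]. In the stable range, Morita, Sakasai and Suzuki [MSS] proved that $\mathfrak i_g(k)=0$ for $k=4,5,6$, and conjectured it for all $k\neq2$. Kupers and Randal-Williams [KR] showed that the stable kernel is central and consists of trivial representations. Naef and Willwacher [NW], building on their work with Felder [FNW], then proved the conjecture: $\mathfrak i_g(k)=0$ for $3\le k\le g/3$.

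We consider a fixed surface and all degrees.

**Theorem 1.1.** *Let $n\ge4$ be even. There is a number $g_n$ such that, if $g\ge g_n$ and $g+n/2$ is odd, then $\mathfrak i_g/[\mathrm{Gr}\,\mathfrak t_g,\mathfrak i_g]$ has a non-zero $\mathrm{Sp}$-invariant element of degree*
$$w=2(n^2-1)g-4 .$$
*Equivalently, $H_2(\mathfrak m_g)_w^{\mathrm{Sp}}\ne0$.*

The subscript denotes the weight, that is, the grading induced by the degree.

**Corollary 1.2.** (i) *For every sufficiently large $g$, the geometric Johnson homomorphism is not injective and $\mathfrak m_g$ is not quadratically presented. More precisely, $\mathfrak i_g(30g-4)^{\mathrm{Sp}}\neq0$ for $g$ odd and $\mathfrak i_g(70g-4)^{\mathrm{Sp}}\ne0$ for $g$ even.*

(ii) *Given $C$, for all sufficiently large $g$ we have $\dim H_2(\mathfrak m_g)^{\mathrm{Sp}}>C$, and every graded presentation of $\mathfrak m_g$ has a relation of degree greater than $Cg$.*

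On the level of groups we obtain analogues of $d_1$.

**Theorem 1.3.** *For $n,g,w$ as in Theorem 1.1, there is an $\mathcal M_g$-invariant homomorphism*
$$d^{(n)}:\mathcal M_g(w+1)\to\mathbb Q$$
*which vanishes on $\mathcal I_g(w+1)$ and is non-trivial on $\mathcal M_g(k)$ for every $k>w$. Any finitely many of these, together with $d_1$, are linearly independent on each $\mathcal M_g(k)$ on which they are all defined.*

Thus the number of independent invariants of this kind tends to infinity with $g$. We do not compute $g_n$, and we do not claim that our degrees are the first in which the two filtrations differ again.

We use the graph complex of [FNW], the homology of Littlewood complexes due to Sam, Snowden and Weyman [SSW], and the splitting subgroups of Serganova and Sherman [SS]. The connection between Pfaffian syzygies and the periplectic Lie superalgebra is due to Sam [Sa], and the cycles in Lemma 4.2 are modelled on Sergeev's semi-invariants [Se]. Evaluating graphs on algebras with an odd form goes back to Kontsevich and, for $\mathfrak q(n)$, to Barannikov [B]. The ordinary evaluation vanishes on our cycles, so we use a secondary one, in the spirit of modified traces [GKP].

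Section 2 reduces Theorem 1.1 to graph homology, and Section 3 divides its proof into three propositions. These are proved in Sections 4–6. Section 7 deduces the main results. In Sections 2–6 we extend scalars to $\mathbb C$ and take $g$ large.

## 2. The second homology group and the graph complex

Let $\omega$ be the intersection form on $H$. Let $\Gamma$ be the space of possibly disconnected graphs whose vertices have valence at least three and whose legs are labelled linearly by $H$. Loops are allowed. Edges and legs are odd. A graph with $i$ edges, not counting legs, has *weight* and *degree*
$$k=\sum_v(\mathrm{val}(v)-2),\qquad p=k-i .$$
The differential is $\delta+\Delta$, where $\delta$ splits a vertex and $\Delta$ joins two legs by $\omega$. Distributing connected components makes $\Gamma$ a cocommutative dg coalgebra. It is the Chevalley–Eilenberg complex of the dg Lie algebra $\mathfrak G$ of connected graphs, graded by $p-1$. This is the complex $\mathsf{GC}_{(g),1}$ with tadpoles of [FNW], with the sign of the degree reversed.

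We use the subscript $g,1$ for a surface with one boundary component. Let $\mathfrak n\subset\mathfrak m_{g,1}$ be the subalgebra generated by $[1^3]\subset\wedge^3H=\mathfrak m_{g,1}(1)$. We need the following results of [FNW]; see [NW, §§2.2, 3.1].

* **(G1)** In every weight, $H_j(\mathfrak G)=0$ for $j>0$, and projection to trees embeds $H_0(\mathfrak G)$ in the Lie algebra of symplectic derivations. The weight one part of $H_*(\mathfrak G)$ is $[1^3]$.
* **(G2)** In weights at most $g/3$, the Lie algebra $\mathfrak n$ is quadratically presented. Also $\mathfrak n(2)=\mathfrak m_{g,1}(2)$.

Let $\mathfrak G'\subset\mathfrak G$ consist of all positive degrees, together with the degree zero cycles whose classes lie in $\mathfrak n$. By (G1), $\mathfrak G'\to\mathfrak n$ is a quasi-isomorphism. This gives an $\mathrm{Sp}$-equivariant map
$$H_2(\mathfrak n)\to H_2(\Gamma).\tag{2.1}$$

**Proposition 2.1.** *For $k\geq4$ there are equivariant isomorphisms*
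$$H_2(\mathfrak n)_k\cong(\mathfrak i_g/[\mathrm{Gr}\,\mathfrak t_g,\mathfrak i_g])_k\cong H_2(\mathfrak m_g)_k .$$

*Proof.* The second isomorphism, and the isomorphism $\mathfrak i_{g,1}\cong\mathfrak i_g$, are in [MSS, §§2, 3].

Put $\mathfrak u=\mathrm{Gr}\,\mathfrak t_{g,1}/\mathfrak i_{g,1}(2)$. It is quadratically presented [H1] and agrees with $\mathfrak m_{g,1}$ in degrees at most three [M2]. Let $\tilde{\mathfrak n}\subset\mathfrak u$ be generated by $[1^3]$. By (G2) it contains $\mathfrak u(2)$. Hence it is an ideal, with abelian quotient $H$.

Consider the Hochschild–Serre spectral sequence of this extension. The groups $H_2(H;H_1(\tilde{\mathfrak n}))$ and $H_3(H)$ have weight three, and $H_2(\mathfrak u)$ has weight two. Therefore
$$H_2(\tilde{\mathfrak n})_k=H\cdot H_2(\tilde{\mathfrak n})_{k-1}\qquad(k\ge4).$$
Since $H_2(\tilde{\mathfrak n})_3=H_2(\mathfrak n)_3=0$, all these groups vanish. The five-term sequence of $\tilde{\mathfrak n}\to\mathfrak n$ now gives $H_2(\mathfrak n)_k\cong(\mathfrak i_{g,1}/[\tilde{\mathfrak n},\mathfrak i_{g,1}])_k$.

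Finally, $H\subset\mathfrak u(1)$ lies in the point-pushing ideal. This ideal injects into $\mathfrak m_{g,1}$ [MSS, §3], so it commutes with $\mathfrak i_{g,1}$. ∎

## 3. Method of proving Theorem 1.1

Fix an even $n\ge4$ and put $s=n^2-1$, so that $w=2sg-4$. Symmetric algebras are understood in the super sense, and $\Pi$ reverses parity.

### 3.1. Evaluation of graphs

Let $G=Q(n)$. Both the even part $\mathfrak q_0$ and the odd part $\mathfrak q_1$ of its Lie superalgebra are copies of $\mathfrak{gl}_n$, and the bracket of odd elements is the anticommutator. Put
$$V=\Pi\,\mathfrak{psq}(n)=U\oplus\bar U,$$
where $U=\mathfrak{sl}_n$ is even and $\bar U=\mathfrak{gl}_n/\mathbb C$ is odd. An element $x\in\mathfrak q_1$ acts by
$$U\to\bar U,\quad u\mapsto xu+ux,\qquad\qquad \bar U\to U,\quad\xi\mapsto[x,\xi].\tag{3.1}$$
Choose bases $e_a$ of $U$ and $\bar e_a$ of $\bar U$ which are dual under the trace form. Then $\beta=\sum e_a\bar e_a\in\mathrm{Sym}^2V$ is $G$-invariant. The bracket of $\mathfrak{psq}(n)$ corresponds to an invariant even cubic form $S=f_0+\pi_0$ on $V$. Here $f_0$ and $\pi_0$ are non-zero multiples of $\operatorname{tr}u^3$ and $\operatorname{tr}u\xi^2$.

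Set
$$R=R(V)=\mathrm{Sym}\Big(\bigoplus_{j\ge3}\mathrm{Sym}^jV\Big),\qquad O=O(V)=\mathrm{Sym}(\Pi H\otimes V^*).$$
We regard a generator of $R$ in $\mathrm{Sym}^jV$ as a vertex, of weight $j-2$ and degree $j-3$. Splitting a vertex and inserting $\beta$ defines a differential $\delta$ on $R$. The degree zero part $R_0$ is the algebra of functions on the superspace of cubic forms. By the Jacobi identity, evaluation at $S$ is a $G$-invariant chain map $\varepsilon:R\to\mathbb C$.

Grade $O$ by half the polynomial degree. The pairing $\omega\otimes\beta$ defines a differential
$$\Delta=\sum_\alpha\frac{\partial}{\partial\theta_\alpha}\frac{\partial}{\partial y_\alpha}$$
on $O$. The $2sg$ odd generators $\theta_\alpha$ span $\Pi H\otimes U^*$, and the $y_\alpha$ are even. The homology of $O$ is the line spanned by $\prod\theta_\alpha$, as one sees for a single pair of variables. Write $\int:O\to\mathbb C$ for the coefficient of this monomial. The group $G$ acts trivially on $H_*(O)$.

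Replace each edge of a graph by $\beta$, and each leg $h$ by $\sum v_a\otimes(h\otimes v^a)$, where $v_a,v^a$ are dual bases of $V,V^*$. This defines a chain map
$$\mathrm{ev}:\Gamma\to R\otimes O .$$
It preserves degrees up to a shift depending on the weight, and we suppress such overall shifts. Its image is invariant under the stabilizer of $\beta$.

### 3.2. The secondary evaluation

We recall some facts about a supergroup with reductive even part [SS, §2]. Its projective and injective modules coincide, and they form a tensor ideal. Restriction and induction between such supergroups are exact and preserve projectives.

Since $\wedge^{\mathrm{top}}\mathfrak q_1$ is trivial, $\mathbb C[G]$ has a non-zero two-sided integral, unique up to scale [MaSS]. Averaging gives a natural map $\mathrm{Tr}:M_G\to M^G$ from coinvariants to invariants. It is an isomorphism for $M=\mathbb C[G]$, and hence for every projective $M$.

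Decompose $R(V)=\bigoplus_\mu R_\mu\otimes\mathbb S_\mu V$ into Schur functors. Let $R^{\mathrm{typ}}$ be the sum over the partitions $\mu$ containing the $s\times s$ square. We use the standard theory of these modules [CW, Chapters 2, 3]. Those in $R^{\mathrm{typ}}$ are typical, so $R^{\mathrm{typ}}$ is projective over $\mathrm{GL}(V)$ and over $G$. It is a subcomplex, since $\delta$ only adds boxes. It maps to zero in $R(V')$ whenever $\dim V'=(s'|s')$ with $s'<s$.

**Proposition 3.1.** *For large $g$ with $g+n/2$ odd, there is an $\mathrm{Sp}$-invariant cycle $z\in\Gamma$ of weight $w$ and degree two, made of trivalent graphs, such that*
$$\bar z:=\int\mathrm{ev}(z)\in R_0^{\mathrm{typ}}\qquad\text{and}\qquad\varepsilon(\mathrm{Tr}^{-1}\bar z)\ne0 .$$

**Proposition 3.2.** *The cycle $z$ can be chosen so that its class lies in the image of (2.1).*

**Proposition 3.3.** *A cycle with the properties in Proposition 3.1 is not a boundary.*

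## 4. Construction of the cycle

Let $\mathfrak{pe}\subset\mathfrak{gl}(V)$ be the stabilizer of $\beta$. Its even part is $\mathfrak{gl}(U)$, acting dually on $\bar U$. Its odd part is $\mathfrak{pe}_1\cong\mathrm{Sym}^2U^*\oplus\wedge^2U$. Thus $\dim\mathfrak{pe}_1=s^2$ and $\wedge^{\mathrm{top}}\mathfrak{pe}_1=\det^{-2}$.

Call a vector a *semi-invariant* if $\mathfrak{pe}_1$ kills it and $\mathrm{GL}(U)$ acts on it by $\det^{2g}$. Since $\mathfrak{pe}$ acts on $H_*(O)$ by the inverse character, $\int\mathrm{ev}$ sends $\Delta$-cycles to semi-invariants. We first construct $\bar z$, and then realize it by graphs.

### 4.1. An auxiliary invariant

The even cubic forms on $V$ are the pairs $(f,\pi)$ in
$$\mathcal S=\mathrm{Sym}^3U^*\oplus(U^*\otimes\wedge^2\bar U^*).$$
Call $f$ *decomposable* if it is a sum of cubics on the two summands of a non-trivial decomposition of $U$.

Consider the centre
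$$Z(f)=\{A\in\operatorname{End}U: f(Au,v,v')=f(u,Av,v')\text{ for all }u,v,v'\}.$$
The condition $\dim Z(f)\ge2$ defines a closed invariant cone containing the decomposable cubics. It does not contain $f_0$. Indeed, $f_0$ is non-degenerate, so $Z(f_0)$ is a commutative algebra, and it is normalized by $\mathrm{PGL}_n$. This connected group acts irreducibly on $U$. Hence $Z(f_0)$ has neither a nilradical nor a non-trivial idempotent.

By Kempf's theorem [Ke], the orbit of a vector is closed if its stabilizer lies in no proper parabolic subgroup. So the $\mathrm{SL}(U)\times\mathrm{SL}(\bar U)$-orbits of $f_0$ and of $\pi_0$ are closed. We may therefore choose homogeneous invariants $\Phi_1(f)$ and $\Phi_2(\pi)$ of this group, non-zero at $f_0$ and $\pi_0$, such that
$$\Phi_1\text{ vanishes on all decomposable cubics.}\tag{4.1}$$
After taking powers, both have degree $se$ with $e$ even. Put $\Phi=\Phi_1\Phi_2\in R_0$. It has weight $2se$, degree $4e$ in each $e_a$, and degree $2e$ in each $\bar e_a$. The group $\mathrm{GL}(U)$ acts on it by $\det^{2e}$.

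The $\mathrm{SL}(U)$-orbit of $S$ is closed for the same reason. Let $\mathbb G_m$ act on $\mathcal S$ by scaling. Then the $\mathrm{GL}(U)\times\mathbb G_m$-orbit of $S$ is closed in $\{\Phi\neq0\}$. To see this, note that $(\Phi_1,\Phi_2)$ maps this open set equivariantly to the homogeneous space $\mathbb G_m^2$, and that the orbit meets a fibre in finitely many closed $\mathrm{SL}(U)$-orbits.

### 4.2. The semi-invariant

From now on, $O(1)$ denotes a quantity bounded in terms of $n$ and the choices depending on $n$, but independently of $g$.

**Lemma 4.1.** *If $g$ is large and $g+n/2$ is odd, there is a semi-invariant $\bar z\in R_0^{\mathrm{typ}}$ of weight $w$ with $\varepsilon(\mathrm{Tr}^{-1}\bar z)\ne0$. It lies in the $\mathfrak{gl}(V)$-module generated by a product $\Phi^N\varphi'$, where $N=g/e+O(1)$ and $\varphi'\in R_0$ has weight $O(1)$.*

*Proof.* The derivation superalgebra of $\mathfrak{psq}(n)$ is $\mathfrak q(n)/\mathbb C$ [Ka, §5.1]. So the annihilator of $S$ in $\mathfrak{pe}_1$ is $\mathfrak q_1$. Choose a basis $X_1,\dots,X_m$ of a complement.

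The algebra $R_0$ is the tensor product of $\mathbb C[\mathcal S]$ and an exterior algebra. For $\varphi$ of exterior degree $m$, put
$$\lambda(\varphi)=\varepsilon(X_1\cdots X_m\varphi).$$
This depends only on the value of $\varphi$ at $S\in\mathcal S$. It is a non-zero functional, because the odd cubic forms $X_aS$ are linearly independent. A product of fewer than $m$ of the $X_a$ gives zero.

Suppose that $A\in\mathrm{GL}(U)$ satisfies $S\circ A=\zeta S$. Looking at $\pi_0$, we find $A=c\vartheta$ with $\vartheta\in\operatorname{Aut}\mathfrak{sl}_n$ and $\zeta=c^{-1}$. Looking at $f_0$, we find $c^4=\sigma$, where $\sigma=1$ if $\vartheta$ is inner and $\sigma=-1$ otherwise.

By (3.1), conjugation by $A$ acts on $\mathfrak{sl}_n\subset\mathfrak q_1$ by $c^2\vartheta$, and on the identity matrix by $c^{-2}$. As $n$ is even and $c^8=1$,
$$\det(A|\mathfrak q_1)=c^{2s-2}\det\vartheta=\sigma\det\vartheta .$$
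For $\varphi$ of weight $w$ we have
$$\lambda(A\varphi)=\zeta^w\det(A|\mathfrak{pe}_1/\mathfrak q_1)^{-1}\lambda(\varphi)=c^{-w}\,\sigma\det\vartheta\,(\det A)^2\,\lambda(\varphi).$$
Since $w=2sg-4$ and $s$ is odd, this factor equals $(\det A)^{2g+2}$ exactly when $\sigma^g=\det\vartheta$. This is trivial for inner $\vartheta$. For $\vartheta(u)=-u^t$ we have
$$\det\vartheta=(-1)^{n(n+1)/2-1}=(-1)^{n/2+1},$$
so the condition is our parity assumption.

The orbit of $S$ is closed in $\{\Phi\ne0\}$, and its stabilizer is reductive. The calculation above therefore gives $\varphi\in R_0[\Phi^{-1}]$ of exterior degree $m$ and weight $w$, on which $\mathrm{GL}(U)$ acts by $\det^{2g+2}$, with $\lambda(\varphi)\ne0$. This part of the argument works for every integer $g$ of the right parity. Multiplication by $\Phi$ changes $g$ to $g+e$. Making one choice for each residue class modulo $e$, we obtain $\varphi=\Phi^N\varphi'$ as in the statement.

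We have $\mathbb S_\mu V=\bigoplus_\nu\mathbb S_\nu U\otimes\mathbb S_{(\mu/\nu)'}U^*$, where the prime denotes transposition. This can contain $\det^{2g+2}$ only if $\mu_s\ge2g+2$. Thus $\varphi\in R^{\mathrm{typ}}$ for large $g$.

Now consider the $\mathfrak{pe}$-module
$$M=\mathcal U(\mathfrak{pe})\otimes_{\mathcal U(\mathfrak{gl}(U))}\det{}^{2g+2}.$$
Induction and coinduction from the even part differ by $\wedge^{\mathrm{top}}\mathfrak{pe}_1$ [BF]. So $M$ contains a non-zero semi-invariant $v$. Its leading Poincaré–Birkhoff–Witt symbol is annihilated by $\mathfrak{pe}_1$, and hence has the top degree $s^2$.

The module $M$ is projective over $G$, so $v=\mathrm{Tr}\,v'$ for some $v'$. We may take $v'$ to be a combination of ordered monomials in $X_1,\dots,X_m$, since these span the coinvariants. The operator $\mathrm{Tr}$ raises the filtration degree by at most $\dim\mathfrak q_1=s^2-m$. Consequently $X_1\cdots X_m$ has a non-zero coefficient in $v'$.

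Map $M$ to $R_0^{\mathrm{typ}}$ by sending its generator to $\varphi$, and let $\bar z$ be the image of $v$. Then $\varepsilon(\mathrm{Tr}^{-1}\bar z)$ is a non-zero multiple of $\lambda(\varphi)$. ∎

### 4.3. Realization by graphs

For a superspace $E$, put
$$K(E)=\mathrm{Sym}(\Pi\,\mathrm{Sym}^2E)\otimes\mathrm{Sym}(E\otimes\Pi H)=\bigoplus_\mu\mathbb S_\mu E\otimes K_\mu .$$
Its generators are edges $[x,x']$ and legs $x(h)$, and $\Delta$ joins two legs. A graph is obtained from its vertices by filling their half-edges with edges and legs. Hence
$$(\Gamma,\Delta)=\bigoplus_\mu R_\mu\otimes(K_\mu,\Delta).\tag{4.2}$$
The map $\int\mathrm{ev}$ is induced by maps $K_\mu\to\mathbb S_\mu V$.

**Lemma 4.2.** *Every semi-invariant in $\mathbb S_\mu V$ is the image of an $\mathrm{Sp}$-invariant cycle of $K_\mu$.*

*Proof.* Order the basis of $V$ as $\bar e_1,e_1,\dots,\bar e_s,e_s$, and let $\mathfrak b^-$ be the lower triangular subalgebra. One has $\mathfrak b^-\beta=\mathrm{Sym}^2V$, so $\mathfrak{gl}(V)=\mathfrak{pe}+\mathfrak b^-$. The dual of $\mathbb S_\mu V$ is therefore generated over $\mathfrak{pe}$ by its lowest weight vector. It follows that a semi-invariant is determined by its coefficient on the highest weight line.

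The highest weight has coordinate $(\mu_j-j)_+$ at $e_j$ and $(\mu'_j-j+1)_+$ at $\bar e_j$. Thus a non-zero semi-invariant is unique up to scale, and its existence forces
$$\mu'_j=s+\kappa_j,\qquad\mu_j=2g+s+1+\kappa_j\qquad(1\le j\le s)$$
for a partition $\kappa$ with at most $s$ parts.

Let $E$ have even basis $x_1,\dots,x_s$ and odd basis $\bar x_1,\dots,\bar x_s$. With $h$ running through a basis of $H$, put
$$c_\mu=\prod_{j,h}x_j(h)\cdot\prod_{i\le j}[x_i,x_j]\cdot\prod_j\det\big([x_a,\bar x_b]\big)_{a,b\le j}^{\kappa_j-\kappa_{j+1}} .$$
This is $\mathrm{Sp}$-invariant. Every odd generator $[x_i,x_j]$ already occurs in it, so it is a cycle. For the same reason it is a highest weight vector, for the order in which the even basis vectors come first. Its weight is that of $\mathbb S_\mu E$.

Its image in $\mathrm{Sym}(E\otimes V)$ is, up to sign,
$$\det(x_i\otimes e_a)^{2g}\cdot\prod_{i\le j}\beta(x_i,x_j)\cdot\prod_j\det\big(\beta(x_a,\bar x_b)\big)_{a,b\le j}^{\kappa_j-\kappa_{j+1}} .$$
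Specialize the even matrices $(x_i\otimes e_a)$ and $(\bar x_i\otimes\bar e_a)$ to the identity. The determinants become units, and the $\beta(x_i,x_j)$ become independent odd linear forms. So the image is non-zero, and it spans the semi-invariants. ∎

Let $D(V)\subset R_0$ be the $\mathfrak{gl}(V)$-module generated by the partial derivatives of $\Phi^N$ of all orders. It is closed under differentiation. Its multiplicity spaces define a polynomial subfunctor $D\subset R$, involving only those $\mu$ with $\mathbb S_\mu V\ne0$. This class of partitions is closed under taking subpartitions. Hence $D$ is a subcoalgebra for the coproduct which distributes vertices.

Choose $C\ge1$, independent of $g$, which bounds the weight of $\varphi'$. Put
$$B=D\cdot R_{\text{weight}\le C},\qquad\mathcal B=\bigoplus_\mu B_\mu\otimes K_\mu\subset\Gamma .$$
Then $\mathcal B$ is a subcoalgebra and is closed under $\Delta$. It is also closed under $\delta$, because the vertices in $D$ are trivalent.

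*Proof of Proposition 3.1.* The element $\bar z$ of Lemma 4.1 lies in $B(V)$. Apply Lemma 4.2 to its isotypic components. We get an invariant trivalent $\Delta$-cycle $z\in\mathcal B$ with $2sg$ legs and $\int\mathrm{ev}(z)=\bar z$. It is killed by $\delta$, and its degree is $(2sg-w)/2=2$. ∎

## 5. Proof of Proposition 3.2

We do not know the homology of $\Gamma$ in weights below $w$. Condition (4.1) lets us control the homology of $\mathcal B$ instead.

The complex $K_\nu$ is dual to the Littlewood complex of $\nu'$. We use [SSW, Theorem 3.6] in its Weyl group form. Put $\rho_j=\nu_j-j-g$ for $j\ge1$. Then $K_\nu$ is acyclic unless $\rho_j+\rho_l\ne0$ for all $j\le l$. In that case its homology is concentrated in the part with
$$i=\sum_ja_j\ \text{ edges},\qquad a_j=\#\{l\ge j:\rho_j+\rho_l>0\}.\tag{5.1}$$

**Lemma 5.1.** *For large $g$, we have $H_p(\mathcal B)_k=0$ if $p\le1$ and $2\le k<w$.*

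*Proof.* Filter $\mathcal B$ by the number of vertices. It suffices to exclude a partition $\nu$ which occurs in $B$ in weight $k$, has $K_\nu$ not acyclic, and satisfies $p=k-i\le1$.

The module $D(V)$ is obtained from the derivatives of $\Phi^N$ by applying at most $2s^2$ odd elements of $\mathfrak{gl}(V)$. Passing from $D$ to $B$ adds $O(1)$ boxes. It follows that $\nu_{s+1}$ and $\nu'_{s+1}$ are $O(1)$. It also follows that some monomial $\mathbf m$ of $\Phi^N$ has a divisor $\mathbf m'$ whose degrees in $e_j$ and $\bar e_j$ are $\nu_j+O(1)$ and $\nu_j'+O(1)$. The corresponding degrees of $\mathbf m$ are $4g+O(1)$ and $2g+O(1)$. In particular $\nu_j\le4g+O(1)$.

If $\rho_j<0$, then $a_j=0$. Suppose that $\rho_j>0$, so that $j\le s$. The sets $\{\nu_l-l\}$ and $\{l-1-\nu'_l\}$ partition $\mathbb Z$. As no $\rho_j+\rho_l$ vanishes, there is a unique $l(j)$ with
$$2g+j-\nu_j=l(j)-1-\nu'_{l(j)} .$$
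The function $l(j)$ is strictly increasing. Counting in (5.1) gives
$$a_j=\nu'_{l(j)}-j+1=\nu_j-2g+l(j)-2j .\tag{5.2}$$
We use the last expression when $l(j)\le s$, and the middle one otherwise. For every $j\le s$ we obtain
$$a_j\le\nu'_j,\qquad a_j\le(\nu_j-2g)_++O(1).$$
In particular,
$$\nu_j-2a_j\ge\min(\nu_j,\,4g-\nu_j)-O(1).\tag{5.3}$$

Since $|\nu|\le3k$, we have
$$3\ge3p\ge|\nu|-3i\ge\sum_{j\le s}\big[(\nu_j-2a_j)+(\nu'_j-a_j)\big]-s^2 .$$
Each expression in parentheses is bounded below, so each is $O(1)$. By (5.3), there is $t$ with $0\le t\le s$ such that
$$(\nu_j,\nu_j',a_j)=\begin{cases}(4g,2g,2g)+O(1)&(j\le t),\\ O(1)&(t<j\le s).\end{cases}$$

If $t=0$, then every $\rho_j$ is negative. Thus $i=0$ and $p=k\ge2$.

If $t=s$, then (5.2) forces $l(j)\le s$ for all $j\le s$, and hence $l(j)=j$. The $j$-th diagonal hook of $\nu$ then has $2a_j+2g$ boxes. Therefore
$$2p+k=3k-2i\ge|\nu|-2i\ge2sg=w+4,$$
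and $p>2$.

Finally let $0<t<s$. The monomial $\mathbf m'$ involves basis vectors of index greater than $t$ only $O(1)$ times. The monomial $\mathbf m/\mathbf m'$ involves those of index at most $t$ only $O(1)$ times. So $\mathbf m$ contains only $O(1)$ factors which are coefficients of $f$ with indices of both kinds. By (4.1), every monomial of $\Phi_1$ contains such a factor, so $\mathbf m$ contains at least $N$ of them. This is impossible for large $g$. ∎

*Proof of Proposition 3.2.* We may assume $[z]\ne0$ in $H_2(\mathcal B)$. The inclusion $\mathcal B\subset\Gamma$ corresponds to a map from Quillen's dg Lie algebra of $\mathcal B$ to $\mathfrak G$. Take a weight graded minimal model of the former. It is free on the reduced homology of $\mathcal B$, with degrees lowered by one.

Let $\mathfrak L$ be the dg subalgebra generated by the generators of weight less than $w$, together with the generator corresponding to $[z]$. By Lemma 5.1, $\mathfrak L$ is non-negatively graded, and its only generators of degree zero are $[1^3]$ in weight one. Hence $\mathfrak L\to\mathfrak G$ lands in $\mathfrak G'$.

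The class $[z]$ comes from the Chevalley–Eilenberg homology of $\mathfrak L$. It therefore comes from that of $\mathfrak G'$, which is $H_2(\mathfrak n)$. ∎

## 6. Proof of Proposition 3.3

The quantity $\varepsilon(\mathrm{Tr}^{-1}\bar z)$ is defined only on the projective part of $R$, whereas a chain bounding $z$ need not evaluate into that part. We shall construct a complex of projectives which receives a map from all of $\Gamma$ in weight $w$.

We work in dg derived categories, and pullbacks and pushouts are homotopy pullbacks and pushouts. Put $r=n/2$ and $L=Q(2)^r\subset G$. By [SS, Theorem 1.1], the constants are a $G$-direct summand of $\mathrm{Ind}_L^G\mathbb C$. This will allow us to work over $L$.

### 6.1. Two facts about $Q(2)$

Let $P=Q(1)^2\subset Q(2)$, and write $\mathrm{Ind}$ for induction from $P$ to $Q(2)$. Let $Q'\subset Q(2)$ and $P'\subset P$ be the kernels of the odd trace.

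The module $\Lambda=\mathrm{Ind}_{Q'}^{Q(2)}\mathbb C$ is an extension of $\Pi\mathbb C$ by $\mathbb C$, and its restriction to $P$ is $\mathrm{Ind}_{P'}^P\mathbb C$. It is the cone of a morphism
$$\eta:\ell\to\mathbb C,\qquad\ell=\Pi\mathbb C[-1].$$
Since $\eta$ has even total parity, the two induced maps $\ell\otimes\ell\to\ell$ agree.

Let $V_*$ be the $(2|2)$-dimensional space of off-diagonal entries in $\Pi\mathfrak q(2)$. Put $O_*=O(V_*)$, which is a complex of $P$-modules.

**Lemma 6.1.** (i) *The unit $\mathbb C\to O_*$ factors through $\eta:O_*\otimes\ell\to O_*$ in the derived category of $P$.*

(ii) *The morphism $\eta$ factors through the unit $\ell\to\mathrm{Ind}\,\mathbb C\otimes\ell$ in the derived category of $Q(2)$.*

*Proof.* (i) It suffices to show that the unit restricts to zero on $P'$. By (3.1), the odd element $\mathrm{diag}(1,-1)$ kills the even part of $V_*$. So its image on $O_*$ lies in the ideal generated by the $y_\alpha$. Thus $\int:O_*\to\mathbb C$ is a strictly $P'$-equivariant quasi-isomorphism. It kills $1$.

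(ii) Modulo its centre, $\mathfrak q(2)$ is the Lie superalgebra of Cartan's calculus for $\mathfrak{sl}_2$. The odd traceless matrices are the contractions $\iota_a$, and the odd identity is a multiple of $d$. Consequently $\mathrm{Ind}\,\mathbb C$ is the algebra $\Omega$ of algebraic differential forms on the quadric $\mathrm{SL}_2/\mathbb G_m$.

Let $\mathrm{vol}$ be the invariant area form. Let $h_a$ be the equivariant Hamiltonians, with $dh_a=-\iota_a\mathrm{vol}$. On $\Omega\oplus\Pi\mathbb C$ define
$$d'\alpha=\Big(d\alpha,\int_{S^2}\alpha_0\,\mathrm{vol}\Big),\qquad\iota_a'\alpha=\Big(\iota_a\alpha,\int_{S^2}h_a\alpha_2\Big),$$
where $\alpha_j$ is the component of $\alpha$ of degree $j$, and let both operators vanish on $\Pi\mathbb C$. Cartan's relations hold by Stokes' theorem.

We obtain an extension of $\Omega$ by $\Pi\mathbb C$. On the constants, $d'$ is non-zero and the $\iota'_a$ vanish. So its restriction to the constants is a non-zero multiple of the class $\eta$. ∎

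### 6.2. The construction for one factor

A *triple* consists of a $Q(2)$-complex $X$, two $P$-complexes $Y_+$ and $Y_0$, and a $P$-map
$$X\to Y_+\oplus Y_-,\qquad\text{where }Y_-=Y_0\otimes O_* .$$
To a triple we attach two pullbacks,
$$F^0=X\times_{\mathrm{Ind}\,Y_-}\mathrm{Ind}\,Y_0,\qquad F=X\times_{\mathrm{Ind}\,Y_-}(\mathrm{Ind}\,Y_-\otimes\ell),$$
formed with the unit of $O_*$ and with $\eta$ respectively. We also attach two pushouts,
$$\mathcal N=\operatorname{colim}\big(F\xleftarrow{\ \eta\ }F\otimes\ell\to\mathrm{Ind}\,Y_+\otimes\ell\big),$$
$$\mathcal N'=\operatorname{colim}\big(X\xleftarrow{\ \eta\ }X\otimes\ell\to\mathrm{Ind}(Y_+\oplus Y_-)\otimes\ell\big).$$
There are natural transformations
$$F^0\to F\to\mathcal N\to\mathcal N' .\tag{6.1}$$
The first comes from Lemma 6.1(i), and the second is canonical.

For the third, let $a$ be the composite $F\to X\to\mathcal N'$, and let $b$ be the composite $F\to\mathrm{Ind}\,Y_-\otimes\ell\to\mathcal N'$. Let $j_\pm$ be the composites
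$$F\otimes\ell\to X\otimes\ell\to\mathrm{Ind}\,Y_\pm\otimes\ell\to\mathcal N'.$$
The definition of $\mathcal N'$ gives a homotopy $a\eta\simeq j_++j_-$. The definition of $F$ gives a homotopy $b\eta\simeq j_-$. Hence $(a-b)\eta\simeq j_+$. So $a-b$ and the canonical map on $\mathrm{Ind}\,Y_+\otimes\ell$ define $\mathcal N\to\mathcal N'$.

We record three properties.

* **(a)** $\mathcal N$ is a finite extension of shifts of $\mathrm{Ind}\,Y_+$, $X\otimes\Lambda$ and $\mathrm{Ind}(Y_-\otimes\Lambda)$. This is because the cone of $\eta$ on $F$ is $F\otimes\Lambda$.
* **(b)** If $Y_0=0$, then $F^0=X$ and the composite (6.1) is the canonical map $X\to\mathcal N'$.
* **(c)** $\mathcal N'$ depends only on the arrow $X\to Y_+\oplus Y_-$. For an identity arrow, Lemma 6.1(ii) and the projection formula give a natural retraction $\mathcal N'\to X$.

All these constructions use only induction, cones, and tensor products with fixed complexes, maps and homotopies. They therefore respect any additional commuting group action. So we may apply them in each variable to an *$r$-fold triple*, meaning a commutative diagram which is a triple for each factor of $L$. We keep the same notation for the iterated functors.

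### 6.3. The construction for $L$

We restrict to weight $w$. Call $\{2i-1,2i\}$ the $i$-th *block*. For $I\subset\{1,\dots,r\}$, let $L_I\subset L$ be obtained by replacing $Q(2)$ with $P$ in the positions $i\in I$. The factors of $L_I$ correspond to *cells*: the blocks outside $I$, and the single indices in the blocks of $I$. The centre $T_I$ of $L_I$ is a torus, with one basic character $\epsilon_a$ for each cell.

Divide $R$ by the ideal generated by the vertices of non-zero $T_I$-weight. This ideal is stable under $\delta$ and is killed by $\varepsilon$. Given a monomial of the quotient, join two cells $a,b$ if a vector of $V$ of weight $\pm(\epsilon_a-\epsilon_b)$ occurs in it. The resulting connected components are determined by the linear span of the weights that occur.

The differential preserves this span. Indeed, when a vertex splits into two vertices of weight zero, each new weight is minus a sum of old ones. So the quotient is a direct sum of complexes of $L_I$-modules, indexed by the partitions into components.

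Let $R_I$ be the summand in which every block is joined to another block. Write $R_I=\bigoplus_{J\subset I}R_{I,J}$, where $J$ is the set of those blocks in $I$ that contain an isolated index. There are compatible maps $R\to R_I\to R_{I'}$ for $I\subset I'$. They commute with $\varepsilon$ from $R_\emptyset$ onwards.

Each discarded summand, and each $R_{I,J}$ with $J\ne\emptyset$, is a quotient of $R(V')$ for a proper summand $V'\subset V$ of dimension $(s'|s')$. Hence
$$R^{\mathrm{typ}}\text{ maps to zero in all these summands.}\tag{6.2}$$

Define $O_J$ like $O$, but omitting the off-diagonal entries inside the blocks of $J$. Then $O=O_J\otimes O_*^{\otimes J}$. We obtain an $r$-fold triple $\mathbf X$ as follows. Its entry of type $Y_0$ in the positions $J$, of type $Y_+$ in the positions $I\setminus J$, and of type $X$ elsewhere, is
$$R_{I,J}\otimes O_J .$$

**Lemma 6.2.** *$\mathcal N(\mathbf X)$ is equivalent to a bounded complex of projective $L$-modules.*

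*Proof.* The complex $O$ is equivalent to a shift of $\mathbb C$. By (a), it suffices to prove that the terms of
$$R_{I,J}\otimes\bigotimes_{i\notin I\setminus J}\Lambda_i$$
are projective over $L_I$. Here $\Lambda_i$ is the module $\Lambda$ for the $i$-th factor.

The weight space of $V$ for $\epsilon_a-\epsilon_b$ is a direct summand of $E_a\otimes E_b^*$, where $E_a$ is the standard module of the factor for the cell $a$. So each term of $R_{I,J}$ is a sum of direct summands of modules $(W_1\boxtimes\dots\boxtimes W_r)\otimes M$, with $W_i$ as follows.

* If $i\notin I$, it is the standard module of $Q(2)$ or its dual.
* If $i\in J$, it is the standard module of one factor of $P$, or its dual.
* If $i\in I\setminus J$, it is a tensor product of such modules for both factors of $P$.

Restrict $W_i$ to $Q'$, $P'$ or $P$ respectively. In each case the brackets of odd elements are central, and the central character of $W_i$ turns them into a non-degenerate quadratic form. Its Clifford algebra is semisimple, so the restriction is projective. In the first two cases $W_i\otimes\Lambda_i$ is induced from this restriction, and is therefore projective as well. The lemma follows. ∎

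*Proof of Proposition 3.3.* In $\mathrm{ev}$ of a graph, a variable $h\otimes v^a$ always occurs together with $v_a$. So its component in $R_{I,J}\otimes O$ lies in $R_{I,J}\otimes O_J$. These strictly compatible maps define
$$\Gamma_w\to F^0(\mathbf X)\to\mathcal N(\mathbf X).\tag{6.3}$$
Next, $\varepsilon$ maps the cube $(R_I\otimes O)_I$ to the constant cube $O$. Using (c), we get
$$\mathcal N(\mathbf X)\to\mathcal N'(\mathbf X)\to O\simeq\mathbb C .$$

Put $Z=R_0^{\mathrm{typ}}\otimes O$, which is equivalent to $R_0^{\mathrm{typ}}$. By (6.2), the $r$-fold triple with entries $Z$ for $J=\emptyset$, and zero otherwise, maps to $\mathbf X$. By (b) and naturality, we obtain a factorization over $L$
$$\varepsilon:\ R_0^{\mathrm{typ}}\longrightarrow\mathcal N(\mathbf X)\longrightarrow\mathbb C .$$
The first map sends $\bar z$ to the class of the image of $z$ under (6.3), since the two maps to $F^0(\mathbf X)$ agree on $\mathrm{ev}(z)\in Z$.

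Now induce to $G$, and use the retraction $\mathrm{Ind}_L^G\mathbb C\to\mathbb C$. By Lemma 6.2 we get a factorization over $G$
$$\varepsilon:\ R_0^{\mathrm{typ}}\xrightarrow{\ \alpha\ }\mathcal P\xrightarrow{\ \gamma\ }\mathbb C,$$
where $\mathcal P$ is a bounded complex of projectives. Its terms are also injective, so $\alpha$ and $\gamma$ are represented by equivariant chain maps.

Suppose that $z$ is a boundary in $\Gamma$. Then $\alpha(\bar z)$ is a boundary in $\mathcal P^G$. Since $\mathrm{Tr}:\mathcal P_G\to\mathcal P^G$ is a natural isomorphism of complexes, $\alpha(\mathrm{Tr}^{-1}\bar z)$ is a boundary in $\mathcal P_G$. Applying $\gamma$ gives $\varepsilon(\mathrm{Tr}^{-1}\bar z)=0$, a contradiction. ∎

## 7. Proofs of the main results

*Proof of Theorem 1.1.* By Propositions 3.1–3.3, the image of (2.1) contains a non-zero invariant of weight $w$. Semisimplicity gives $H_2(\mathfrak n)_w^{\mathrm{Sp}}\neq0$. This statement descends to $\mathbb Q$, and Proposition 2.1 finishes the proof. ∎

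*Proof of Corollary 1.2.* For (i), take $n=4$ and $n=6$. For (ii), take finitely many values of $n$ in each of the classes $0$ and $2$ modulo $4$, sufficiently many and sufficiently large, and let $g$ exceed all the corresponding $g_n$. Different values of $n$ give classes of different weights. A non-zero class in $H_2(\mathfrak m_g)_w$ forces a relation of degree $w$. ∎

*Proof of Theorem 1.3.* Let $\mathfrak t$ be the Malcev Lie algebra of $\mathcal I_g$. Let $\mathfrak k$ be the kernel of its outer action on the Malcev Lie algebra of the surface group. By [H1], this action and the bracket are morphisms of mixed Hodge structures, and the weight filtration of $\mathfrak t$ is its lower central series $\mathfrak t^{\ge k}$. Put $\mathfrak k^{\ge k}=\mathfrak k\cap\mathfrak t^{\ge k}$.

Exactness of the associated graded functor gives $\mathrm{Gr}\,\mathfrak k=\mathfrak i_g$. It also shows that
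$$\mathfrak a=\mathfrak k/([\mathfrak t,\mathfrak k]+\mathfrak k^{\ge w+1})$$
has the same graded pieces as $\mathfrak i_g/[\mathrm{Gr}\,\mathfrak t_g,\mathfrak i_g]$ in degrees at most $w$.

The group $\mathcal M_g$ acts on $\mathfrak a$ through $\mathrm{Sp}(2g,\mathbb Z)$. The first cohomology of this group with algebraic coefficients vanishes [R], so the filtration of $\mathfrak a$ splits equivariantly. By Theorem 1.1 there is an invariant functional $\phi_n:\mathfrak a\to\mathbb Q$ which is non-zero on $\mathfrak k^{\ge w}$.

The Malcev Lie algebra of $\mathcal I_g/\mathcal M_g(k)$ is $\mathfrak t/(\mathfrak k+\mathfrak t^{\ge k})$, as one sees on graded pieces. Hence that of $\mathcal M_g(k)/\mathcal I_g(k)$ is $\mathfrak k/\mathfrak k^{\ge k}$. Define
$$d^{(n)}=\phi_n\circ\log:\ \mathcal M_g(w+1)/\mathcal I_g(w+1)\to\mathbb Q .$$
It is an invariant homomorphism.

For every $k>w$, the logarithms of the elements of $\mathcal M_g(k)$ span $\mathfrak k/\mathfrak k^{\ge k}$. So $d^{(n)}$ is non-trivial on $\mathcal M_g(k)$, and linear independence can be tested on $\mathfrak k$. The functional $\phi_n$ vanishes on $\mathfrak k^{\ge w+1}$ but not on $\mathfrak k^{\ge w}$. The same holds for $d_1$ with $2$ in place of $w$. These degrees are distinct, which proves independence. ∎

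**Remark 7.1.** The map $\mathfrak i_{g,1}(w)\to\mathfrak t_{g',1}(w)$ is zero for $g'\ge3w$, by [NW]. Thus stabilization of Torelli Lie algebras is not injective. Unlike the class detected by $d_1$, the new classes disappear when enough handles are added.

**Problem 7.2.** Is $\mathfrak i_g$ finite dimensional for fixed $g$? Is $\mathfrak m_g$ finitely presented?

**Problem 7.3.** Give a geometric construction of $d^{(n)}$, for example from flat $\mathfrak{psq}(n)$-connections on the surface.
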